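\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dv}{\operatorname{div}}
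\newcommand{\eps}{\varepsilon}

\title[Nodal intersections]{Asymptotic law of nodal intersections for individual toral eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the number of zeros of a Laplace eigenfunction on the standard two-dimensional torus along a fixed curve. For Gaussian random eigenfunctions its asymptotics were found by Rudnick--Wigman, and its limit distribution by Rossi--Wigman. For individual eigenfunctions Bourgain--Rudnick obtained upper and lower bounds.

We prove an asymptotic law for individual eigenfunctions, valid at all energies and for every analytic curve other than a straight segment. If all the Fourier coefficients are small, then the number of zeros is given by the Kac--Rice formula, whatever their phases. For arbitrary coefficients we describe the limiting densities of zeros. For almost all energies we show that Crofton's formula holds for each single curve, and find the sharp constant in the Bourgain--Rudnick lower bound. The proofs rely on Vojta's height inequality, recently established by OpenAI, and on the uniform $L^p$ bounds that Zhang--Zhang deduced from it.
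\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Toral nodal intersections}

Let $\T=\R^2/\Z^2$, and let $S$ be the set of positive integers that are sums of two squares. For $n\in S$ put
$$\Lambda_n=\{\lambda\in\Z^2:\ |\lambda|^2=n\},\qquad \Nc_n=|\Lambda_n|.$$
With $e(t)=e^{2\pi it}$, the eigenfunctions of $-\Delta$ with eigenvalue $4\pi^2n$ are the sums
\begin{equation}\label{eq:F}
F(x)=\sum_{\lambda\in\Lambda_n}a_\lambda e(\langle\lambda,x\rangle).
\end{equation}
We denote by $\Ec_n$ the set of those which are real-valued and have $\sum|a_\lambda|^2=1$. Given a curve $\Cc\subset\T$ with unit speed parametrization $\gamma:[0,L]\to\T$, the \emph{nodal intersections number} is
$$\Zc_\Cc(F)=\#\{t\in[0,L):\ F(\gamma(t))=0\}.$$

For analytic $\Cc$ with nowhere zero curvature and large $n$, Bourgain and Rudnick \cite{BR12,BR15} proved that
$$B_n^{-5/2}\sqrt n\ll\Zc_\Cc(F)\ll\sqrt n,$$
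the upper bound by the method of Toth and Zelditch \cite{TZ}. Here $B_n$ is the maximal number of points of $\Lambda_n$ on an arc of length $n^{1/4}$. They conjectured that the factor $B_n^{-5/2}$ can be removed. This follows if $B_n$ is bounded, as predicted by Cilleruelo and Granville (see \cite{Arcs} for recent work on short arcs).

\subsection{Nodal intersections for arithmetic random waves}

Much more is known if the $a_\lambda$ are standard complex Gaussians, independent except for $a_{-\lambda}=\overline{a_\lambda}$. For the resulting random wave $T_n$, Rudnick and Wigman \cite{RW} showed that
\begin{equation}\label{eq:mean}
\E[\Zc_\Cc(T_n)]=\sqrt{2n}\,L,
\end{equation}
and that $\Zc_\Cc(T_n)$ concentrates at this value as $\Nc_n\to\infty$. Rossi and Wigman \cite{RoW} determined the fluctuations, which are Gaussian for generic curves and non-Gaussian for the so-called static ones. Chang, Nguyen, Nguyen and Vu \cite{CNNV} extended \eqref{eq:mean} asymptotically to other independent coefficients, for almost all $n$.

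Such models are meant to predict the behaviour of individual eigenfunctions. Attach to $F\in\Ec_n$ the probability measure
$$\nu_F=\sum_{\lambda\in\Lambda_n}|a_\lambda|^2\delta_{\lambda/\sqrt n}$$
on the unit circle. By the Kac--Rice formula, the Gaussian eigenfunction whose coefficients have variances $|a_\lambda|^2$ has on average
\begin{equation}\label{eq:K}
\Kc_\Cc(F):=2\int_0^L\Big(\sum_{\lambda\in\Lambda_n}|a_\lambda|^2\langle\lambda,\dot\gamma(t)\rangle^2\Big)^{1/2}dt
\end{equation}
zeros on $\Cc$. We ask whether $F$ itself has this many.

\subsection{Statement of main results: asymptotic laws for $\Zc_\Cc(F)$}

\subsection*{Conventions} The curve $\Cc$ is fixed, and implied constants may depend on it. We write $\Rightarrow$ for weak convergence of measures, and $\|\cdot\|_p$ for the norm in $L^p(\T)$ or $\ell^p$.

\begin{definition}[Curved curves]
A smooth curve is \emph{curved} if there is no point at which its curvature vanishes to infinite order.
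\end{definition}

An analytic curve is curved unless it is a straight segment. Segments must be left out, since they may lie inside nodal lines. Our first result says that the Gaussian prediction is correct as soon as no single frequency carries a substantial part of the mass.

\begin{theorem}\label{th1}
Let $\Cc$ be analytic and curved. For every $\eps>0$ there is $\delta>0$ such that, for all $n\in S$ and all $F\in\Ec_n$ with $\max_\lambda|a_\lambda|\le\delta$,
$$\left|\frac{\Zc_\Cc(F)}{\Kc_\Cc(F)}-1\right|\le\eps.$$
\end{theorem}

For instance, $\Zc_\Cc(F)\sim\sqrt{2n}\,L$ as $\Nc_n\to\infty$ for \emph{every} $F$ whose coefficients have equal moduli. The law of large numbers for random waves thus needs no randomness in the phases.

\begin{corollary}\label{cor:random}
Let $\Cc$ be analytic and curved, and let $F$ in \eqref{eq:F} be real-valued. Suppose that the moduli $|a_\lambda|$, one for each pair $\pm\lambda$, are independent copies of a fixed random variable with finite nonzero second moment. The arguments may depend on the moduli in any way. Then $\Zc_\Cc(F)/\sqrt n\to\sqrt2L$ in probability as $\Nc_n\to\infty$.
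\end{corollary}

Next we drop all assumptions on the coefficients.

\begin{theorem}\label{th2}
Every sequence $F_j\in\Ec_{n_j}$ with $n_j\to\infty$ has a subsequence along which, for every analytic curved $\Cc$,
\begin{equation}\label{eq:law}
\frac{\Zc_\Cc(F_j)}{\sqrt{n_j}}\to\int_0^L\rho(\gamma(t),\dot\gamma(t))\,dt\in(0,\infty).
\end{equation}
Here $\rho(x,u)$ is the mean density of zeros, on a line of direction $u$, of a stationary random field $f_x$ that does not depend on $\Cc$. This field, given in \eqref{eq:fx}, is a sum of plane waves plus an independent Gaussian field.

If $\Cc$ is only smooth and curved, then the integral in \eqref{eq:law} is positive and is at most the lower limit of the left-hand side.
\end{theorem}

In particular $\Zc_\Cc(F)\gg\sqrt n$ for every curved $\Cc$, all large $n$ and all $F\in\Ec_n$, as Bourgain and Rudnick conjectured. For most energies $\rho(x,u)$ does not depend on $x$, and we can be more precise.

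\begin{definition}[Separated sequences]
A sequence $\{n\}\subset S$ tending to infinity is \emph{separated} if, for every $m$, the least nonzero value of $|\lambda_1+\dots+\lambda_m|$ with $\lambda_i\in\Lambda_n$ tends to infinity along it.
\end{definition}

By \cite[Theorem 1.4]{BMW}, \cite{EH} and a diagonal argument, $S$ contains a separated sequence of relative density one along which $\Lambda_n/\sqrt n$ equidistributes on the circle. For a unit vector $\theta$ set
$$W_\Cc(\theta)=\int_0^L|\langle\theta,\dot\gamma(t)\rangle|\,dt.$$

\begin{theorem}\label{th3}
Let $\Cc$ be analytic and curved, and let $\{n\}\subset S$ be separated.
\begin{enumerate}
\item Uniformly for $F\in\Ec_n$,
\begin{equation}\label{eq:crofton}
\Zc_\Cc(F)=\int_{F^{-1}(0)}W_\Cc\Big(\frac{\nabla F}{|\nabla F|}\Big)\,ds+o(\sqrt n).
\end{equation}
\item If moreover $\Lambda_n/\sqrt n$ equidistributes, then
$$\min_{F\in\Ec_n}\Zc_\Cc(F)\sim2\sqrt n\,\min_\theta W_\Cc(\theta),$$
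and plane waves attain the minimum asymptotically.
\end{enumerate}
\end{theorem}

For a circle, \eqref{eq:crofton} reads $\Zc_\Cc(F)=\frac{2L}{\pi}\len(F^{-1}(0))+o(\sqrt n)$. Counting the zeros on one circle therefore determines the total nodal length asymptotically.

\subsection{Discussion}

The closest deterministic results come from Bourgain's de-randomization method \cite{Bo}, developed by Buckley and Wigman \cite{BW} for nodal domains and by Sartori \cite{Sa} for nodal length. They concern coefficients of nearly equal size and almost all energies, and they average over two-dimensional regions. We follow the same philosophy, with a curve in place of a region and with no restriction on the coefficients or the energy.

The dependence of $\rho$ on $x$ in Theorem \ref{th2} does occur. For $n=k^2+1$ and $F$ proportional to
$$\cos(2\pi kx_1)\cos(2\pi x_2)+\cos(2\pi kx_2)\cos(2\pi x_1),$$
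we have $\rho(x,u)=2|u_1|$ at $x=(\frac14,0)$, and $\rho(x,u)=2|u_2|$ at $x=(0,\frac14)$.

Formula \eqref{eq:K} also sheds light on the dichotomy of \cite{RoW}. A curve is static when $\int_0^L\langle\theta,\dot\gamma\rangle^2dt=L/2$ for all unit $\theta$. In that case $\Kc_\Cc\le\sqrt{2n}\,L$ by Cauchy--Schwarz, so the mean \eqref{eq:mean} is the \emph{maximum} of $\Kc_\Cc$. This accords with the smaller variance and the one-sided limit law found there. Our error terms are ineffective, however, and do not recover those fluctuations. We also leave open the corresponding problem on tori of higher dimension.

All our theorems depend on two results from the recent preprints \cite{OAI} and \cite{ZZ}. We state them in \S\ref{sec:input} and use them without proof.

\section{Outline of the paper}

\subsection{On the proof of the main results}

We choose a point of $\Cc$ at random and view $F$ around it, at the scale $n^{-1/2}$, as a random field. The moments of this field are sums over tuples of frequencies, weighted by the Fourier transform of arc length at $v=\lambda_1+\dots+\lambda_m$. A positivity argument shows that only bounded $v$ matter.

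The main point is then that small coefficients contribute only through antipodal pairs, which gives Wick's formula. Otherwise we could normalize the remaining terms and obtain random lattice points which satisfy a linear relation while being almost \emph{pairwise independent}. Proposition \ref{prop:pair} shows that such random points must have atoms.

Two further difficulties arise in counting zeros. The limit field might vanish identically over a part of $\Cc$, and a positive proportion of the zeros might gather on a very short part of $\Cc$. Both possibilities are excluded in \S\ref{sec:zeros}.

\subsection{The arithmetic input}\label{sec:input}

Heights $h$ are absolute and logarithmic, and the height of a nonzero vector is its projective height. For a number field $E$ put $d(E)=\log|\operatorname{Disc}E|/[E:\Q]$. The first result is the case of empty boundary of Vojta's inequality \cite[Conjecture 2.3]{Vo}.

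\begin{theorem}[{\cite[Theorem A]{OAI}, as stated in \cite[Theorem $\mathrm V_0$]{ZZ}}]\label{th:V}
Let $X$ be a smooth geometrically integral projective variety over a number field $E$, with canonical bundle $K_X$, and let $A$ be ample. For all $D\ge1$ and $\eps>0$ there are a proper closed subset $Z\subset X$ and a constant $C$ such that
$$h_{K_X}(P)\le d(E(P))+\eps h_A(P)+C$$
for all $P\in X(\overline\Q)\setminus Z$ with $[E(P):E]\le D$.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{ZZ}}]\label{th:Lp}
For every $p<\infty$ there is $C_p$ such that $\|F\|_p\le C_p\|F\|_2$ for all $n$ and all complex-valued $F$ of the form \eqref{eq:F}.
\end{theorem}

We identify $\Z^2$ with the integers of the Gaussian field $\K=\Q(\sqrt{-1})$. For $z\in\K^*$ let $\Supp z$ be the set of rational primes below a prime at which $z$ is not a unit. For a projective point $u=(u_1:\dots:u_m)$ with $u_i\in\K^*$ put $\Supp u=\bigcup_i\Supp(u_i/u_m)$. The \emph{weight} of a set $\Pc$ of primes is $w(\Pc)=\sum_{p\in\Pc}\log p$. Considering numerators and denominators gives
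\begin{equation}\label{eq:supp}
w(\Supp z)\le4h(z),\qquad w(\Supp u)\le4m\,h(u).
\end{equation}

\subsection{The limit fields}\label{sec:fields}

Let $F_j\in\Ec_{n_j}$ with $n_j\to\infty$. Enumerate $\Lambda_{n_j}$ as $\lambda_{j,k}$, $1\le|k|\le\Nc_{n_j}/2$, so that $\lambda_{j,-k}=-\lambda_{j,k}$ and the corresponding coefficients satisfy $|a_{j,1}|\ge|a_{j,2}|\ge\cdots$. We call the sequence \emph{regular} if the following hold.
\begin{enumerate}
\item $\Nc_{n_j}$ is constant or tends to infinity. Let $I$ be the set of positive indices $k$ that occur for all large $j$.
\item There are limits $a_{j,k}\to\alpha_k$ and $\lambda_{j,k}/\sqrt{n_j}\to\theta_k$ for $k\in\pm I$, and $\nu_{F_j}\Rightarrow\nu$.
\item For every $b$ in the group $\Z^{(I)}$ of finitely supported integer sequences, $v_j(b)=\sum_kb_k\lambda_{j,k}$ either tends to infinity or is eventually equal to a constant $v(b)$.
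\end{enumerate}
By a diagonal argument every sequence has a regular subsequence.

Let $\Mc\subset\Z^{(I)}$ be the subgroup on which $v(b)$ is defined. For $x\in\T$ set
$$\Gc_x=\Big\{(\zeta_k)_{k\in I}:\ |\zeta_k|=1,\ \ \zeta^b:=\prod_k\zeta_k^{b_k}=e(\langle v(b),x\rangle)\text{ for all }b\in\Mc\Big\}.$$
This is a coset of the compact group $\Gc_0$, which is connected because $\Z^{(I)}/\Mc$ is torsion-free. Let $\zeta$ be uniform on $\Gc_x$ and put $\zeta_{-k}=\overline{\zeta_k}$. Then
\begin{equation}\label{eq:char}
\E[\zeta^b]=e(\langle v(b),x\rangle)\ \text{ for }b\in\Mc,\qquad\E[\zeta^b]=0\ \text{ otherwise}.
\end{equation}
Let $G$ be the centred stationary Gaussian field on $\R^2$, independent of $\zeta$, with covariance $\int e(\langle\theta,z\rangle)\,d\nu_0(\theta)$, where
$$\nu_0=\nu-\sum_{k\in\pm I}|\alpha_k|^2\delta_{\theta_k}\ge0.$$
We define
\begin{equation}\label{eq:fx}
f_x(z)=\sum_{k\in\pm I}\alpha_k\zeta_k\,e(\langle\theta_k,z\rangle)+G(z),
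\end{equation}
and, for a unit vector $u$,
$$\rho(x,u)=\E\,\#\{s\in[0,1):\ f_x(su)=0\}.$$

Call $k\ne l$ \emph{twins} if $\lambda_{j,k}-\lambda_{j,l}$ is eventually constant. By Jarn\'ik's theorem three distinct points of $\Lambda_n$ have diameter $\gg n^{1/6}$, so an index has at most one twin. Twins have the same $\theta_k$, and all other pairs $\zeta_k,\zeta_l$ are orthogonal. Hence the series in \eqref{eq:fx} converges in mean square together with all its derivatives, and $\Delta f_x+4\pi^2f_x=0$.

Since $\sum b_k\theta_k=0$ for $b\in\Mc$, the sequence $(e(\langle\theta_k,z\rangle))_k$ lies in $\Gc_0$ for every $z$. Therefore $f_x$ is stationary. Its spectral measure is at most $2\nu$.

\subsection{Plan of the paper}

In \S\ref{sec:main} we deduce the theorems from three propositions. The first is proved in \S\ref{sec:limit}, using the result on pairwise independence of \S\ref{sec:pair}, and the other two in \S\ref{sec:zeros}. Appendix \ref{app:V} contains the application of Theorem \ref{th:V}, and Appendix \ref{app:len} a lower bound for the nodal length.

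\section{Proofs of the main results}\label{sec:main}

\subsection{Proof of Theorem \ref{th2}}

Let $(F_j)$ be regular, let $\Cc$ be curved, and let $y_j\to y$ in $\T$. The space $C^1(\R^2)$ carries the topology of $C^1$ convergence on compact sets.

\begin{proposition}\label{prop:limit}
If $t$ is uniform on $[0,L]$, then
$$\big(t,\ F_j(\gamma(t)+y_j+\cdot/\sqrt{n_j})\big)\longrightarrow(t,\ f_{\gamma(t)+y})$$
in distribution in $[0,L]\times C^1(\R^2)$.
\end{proposition}

\begin{proposition}\label{prop:nonzero}
For almost every $t$, we have $f_{\gamma(t)+y}(0)\ne0$ almost surely.
\end{proposition}

Put $g_j(t)=F_j(\gamma(t)+y_j)$. For $t\in\R$ let $N_j(t)$ be the number of zeros of $g_j$ in $[t,t+n_j^{-1/2})\cap[0,L)$, so that
\begin{equation}\label{eq:window}
\frac{\Zc_{\Cc+y_j}(F_j)}{\sqrt{n_j}}=\int_\R N_j(t)\,dt.
\end{equation}

\begin{proposition}\label{prop:ui}
Suppose that $\Cc$ is analytic and that
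\begin{equation}\label{eq:tight}
\lim_{\eps\to0}\limsup_{j\to\infty}\meas\{t:\ |g_j(t)|\le\eps\}=0.
\end{equation}
Then $\lim_{R\to\infty}\limsup_{j\to\infty}\int_\R(N_j(t)-R)_+\,dt=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th2} assuming Propositions \ref{prop:limit}--\ref{prop:ui}]
Pass to a regular subsequence. For later use we prove, for analytic $\Cc$, the slightly more general statement
\begin{equation}\label{eq:moving}
\frac{\Zc_{\Cc+y_j}(F_j)}{\sqrt{n_j}}\to\int_0^L\rho(\gamma(t)+y,\dot\gamma(t))\,dt\in(0,\infty).
\end{equation}

Fix $t$ for which the conclusion of Proposition \ref{prop:nonzero} holds, and write $f=f_{\gamma(t)+y}$ and $u=\dot\gamma(t)$. Almost surely $f$ is a nonzero solution of the Helmholtz equation, so its zero set is a smooth curve apart from isolated points. By Sard's theorem $f$ has only simple zeros on almost every line of direction $u$. By Fubini and stationarity, the function $s\mapsto f(su)$ almost surely has only simple zeros, and none at $s=0,1$. Its number of zeros in $[0,1)$ is then stable under $C^1$-small perturbations.

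Now $\sqrt{n_j}\,(\gamma(t+s/\sqrt{n_j})-\gamma(t))\to s\dot\gamma(t)$ in $C^1[0,1]$, uniformly in $t$. Hence Proposition \ref{prop:limit} shows that $N_j(t)$, with $t$ uniform, converges in distribution to the number $N$ of zeros of $f_{\gamma(t)+y}(s\dot\gamma(t))$ in $[0,1)$. For every $R$ we obtain
$$\int_\R\min(N_j(t),R)\,dt\to L\,\E[\min(N,R)].$$
As $L\,\E[N]$ is the integral in \eqref{eq:moving}, letting $R\to\infty$ and using \eqref{eq:window} gives the lower bound for smooth curves. Propositions \ref{prop:limit} and \ref{prop:nonzero} also imply \eqref{eq:tight}. For analytic curves Proposition \ref{prop:ui} therefore gives the matching upper bound, and the finiteness of $\E[N]$.

It remains to prove positivity. Suppose that $\rho(\gamma(t)+y,u)=0$, with $t$, $f$, $u$ as above. Then $f$ has constant sign on $\R u$ almost surely, so
$$\E[f(0)f(su)]=\E[|f(0)|\,|f(su)|].$$
Average over $s$ in a long interval. The right side tends to a limit which is at least $(\E|f(0)|)^2>0$. The left side tends to the spectral mass of $f$ at the two unit vectors orthogonal to $u$. Thus $\dot\gamma(t)$ is orthogonal to an atom of $\nu$. Since $\Cc$ is curved, this happens for only countably many $t$.
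\end{proof}

\subsection{Proofs of Theorem \ref{th1} and Corollary \ref{cor:random}}

\begin{proof}[Proof of Theorem \ref{th1}]
Otherwise there is a sequence of counterexamples $F_j$, for a fixed $\eps$, whose largest coefficients tend to zero. Then $\Nc_{n_j}\to\infty$, so $n_j\to\infty$, and we may assume the sequence regular. All $\alpha_k$ vanish, so $f_x=G$ is Gaussian with spectral measure $\nu$. Rice's formula gives
$$\rho(x,u)=2\Big(\int\langle\theta,u\rangle^2d\nu(\theta)\Big)^{1/2}.$$
By \eqref{eq:moving} and \eqref{eq:K}, the quantities $\Zc_\Cc(F_j)/\sqrt{n_j}$ and $\Kc_\Cc(F_j)/\sqrt{n_j}$ have the same positive limit, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
We may assume $\E|a_\lambda|^2=1$. Then $\max|a_\lambda|^2/\Nc_n\to0$ in probability. As $\Lambda_n$ is invariant under rotation by $\pi/2$, the weak law of large numbers shows that the matrix $(n\Nc_n)^{-1}\sum|a_\lambda|^2\lambda\lambda^{T}$ tends in probability to half the identity. Apply Theorem \ref{th1} to $F/\|F\|_2$.
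\end{proof}

\subsection{Proof of Theorem \ref{th3}}

The next lemma is proved in Appendix \ref{app:len}.

\begin{lemma}\label{lem:len}
Every $F\in\Ec_n$ satisfies $\len(F^{-1}(0))\ge2\sqrt n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th3}]
For a regular sequence with separated energies, $v(b)=0$ for all $b\in\Mc$, so the law of $f_x$ does not depend on $x$. The limit in \eqref{eq:moving} is then the same for all convergent sequences $y_j$. Arguing by subsequences, we get
$$\sup_{F\in\Ec_n}\sup_{y\in\T}|\Zc_{\Cc+y}(F)-\Zc_\Cc(F)|=o(\sqrt n).$$
The area formula for the map $(p,t)\mapsto p-\gamma(t)$ on $F^{-1}(0)\times[0,L)$ shows that $\int_\T\Zc_{\Cc+y}(F)\,dy$ is the integral in \eqref{eq:crofton}. This proves (1).

By Lemma \ref{lem:len} that integral is at least $2\sqrt n\min W_\Cc$. For $F=\sqrt2\cos(2\pi\langle\lambda,x\rangle)$ it equals $2\sqrt n\,W_\Cc(\lambda/\sqrt n)$. This proves (2).
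\end{proof}

\section{Proof of Proposition \ref{prop:limit}}\label{sec:limit}

\subsection{Auxiliary lemmas}

Since $\Cc$ is curved, van der Corput's lemma \cite[Chapter VIII]{St} provides $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:vdc}
\int_Je(\langle v,\gamma(t)\rangle)\,dt\ll(1+|v|)^{-\kappa},
\end{equation}
uniformly for $v\in\Z^2$ and intervals $J\subset[0,L]$.

In the next two lemmas $a_1,\dots,a_m$ are nonnegative functions on $\Lambda_n$ with $\|a_i\|_2\le1$, and $\Phi_i$ is the eigenfunction with coefficients $a_i$. The Fourier coefficients of $\prod_i\Phi_i$ are
\begin{equation}\label{eq:c}
c(v)=\sum_{\lambda_1+\dots+\lambda_m=v}a_1(\lambda_1)\cdots a_m(\lambda_m).
\end{equation}

\begin{lemma}\label{lem:tail}
For $R\ge1$,
$$\sum_{1+|v|\ge R}c(v)(1+|v|)^{-\kappa}\ll_mR^{-\kappa/2}.$$
\end{lemma}

\begin{proof}
For $r\ge1$ let $\Psi$ be the product of two Fej\'er kernels of order $2\lceil r\rceil$. Its Fourier coefficients are nonnegative, and at least $1/4$ for $|v|\le r$. Also $\|\Psi\|_1=1$ and $\|\Psi\|_\infty\ll r^2$. With $q=4/\kappa$, H\"older's inequality and Theorem \ref{th:Lp} give
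$$\sum_{|v|\le r}c(v)\le4\int_\T\Psi\prod_i\Phi_i\le4\|\Psi\|_{q/(q-1)}\prod_i\|\Phi_i\|_{mq}\ll_mr^{\kappa/2}.$$
Now sum over dyadic ranges of $1+|v|$.
\end{proof}

Together with \eqref{eq:vdc}, the case $R=1$ shows that every complex-valued eigenfunction satisfies
\begin{equation}\label{eq:restr}
\int_0^L|F(\gamma(t))|^p\,dt\ll\|F\|_2^p,\qquad p=2,4.
\end{equation}
The same bound then holds on all translates of $\Cc$.

Let $c^*(v)$ be the part of the sum \eqref{eq:c} in which $\lambda_i+\lambda_l\ne0$ for all $i\ne l$.

\begin{lemma}\label{lem:corr}
For all $m\ge1$ and $\eps>0$ there is $\delta>0$, independent of $n$ and $v$, such that $\|a_1\|_\infty\le\delta$ implies $c^*(v)\le\eps$.
\end{lemma}

This rests on the following result, proved in \S\ref{sec:pair}.

\begin{proposition}\label{prop:pair}
For all $m\ge2$ and $B\ge1$ there is $\delta(m,B)>0$ with the following property. Let $\mu_1,\dots,\mu_m$ be finitely supported measures on $\K^*$ of mass at most $1$. Let $X_1,\dots,X_m$ be random elements of $\K^*$ such that each modulus $|X_i|$ is constant, $X_1+\dots+X_m=0$, and
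\begin{equation}\label{eq:pair}
\Pb\big((X_i,X_l)\in E\big)\le B\,(\mu_i\otimes\mu_l)(E)^{1/2}
\end{equation}
for all $i\ne l$ and all sets $E$. Then $\mu_1$ has an atom of mass at least $\delta(m,B)$.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:corr} assuming Proposition \ref{prop:pair}]
The case $m=1$ is trivial. Let $m\ge2$ and suppose $c^*(v)>\eps$. Choose a tuple $(X_1,\dots,X_m)$ among those counted by $c^*(v)$, with probability $\prod_ia_i(\lambda_i)/c^*(v)$, and let $\mu_i=a_i^2$. Given $i\ne l$ and $E$, set
$$\Phi_E(x)=\sum_{(\lambda,\lambda')\in E,\ \lambda+\lambda'\ne0}a_i(\lambda)a_l(\lambda')\,e(\langle\lambda+\lambda',x\rangle).$$
A nonzero vector has at most two representations as $\lambda+\lambda'$, so $\|\Phi_E\|_2^2\le2(\mu_i\otimes\mu_l)(E)$. By positivity of the coefficients and Theorem \ref{th:Lp},
$$c^*(v)\,\Pb\big((X_i,X_l)\in E\big)\le\|\Phi_E\|_2\,\Big\|\prod_{k\ne i,l}\Phi_k\Big\|_2\ll_m(\mu_i\otimes\mu_l)(E)^{1/2}.$$
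Thus \eqref{eq:pair} holds with $B=O_m(1/\eps)$. If $v\ne0$, adjoin $X_{m+1}=-v$ and $\mu_{m+1}=\delta_{-v}$. The new instances of \eqref{eq:pair} follow from the old ones by taking marginals. Proposition \ref{prop:pair} now bounds $\|a_1\|_\infty$ from below in terms of $m$ and $\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}

\begin{proof}
Write $x_j=\gamma(t)+y_j$. By \eqref{eq:restr}, every derivative of $z\mapsto F_j(x_j+z/\sqrt{n_j})$ has bounded second moment, uniformly in $z$ and $j$. Sobolev's inequality gives tightness. It therefore suffices to prove convergence of the finite-dimensional distributions when $t$ is uniform on an arbitrary fixed interval $J\subset[0,L]$.

If $I$ is infinite, choose $K_j\to\infty$ so slowly that
$$\sum_{|k|\le K_j}\big(|a_{j,k}-\alpha_k|+|\lambda_{j,k}/\sqrt{n_j}-\theta_k|\big)\to0,$$
and let $G_j$ be the part of $F_j$ with $|k|>K_j$. If $I$ is finite, let $G_j=0$. In both cases the largest coefficient of $G_j$ tends to zero, and $\nu_{G_j}\Rightarrow\nu_0$.

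Fix $b\in\Z^{(I)}$ and $z_1,\dots,z_r\in\R^2$, and let $c_j(v)$ be the Fourier coefficients of
$$\Pi_j(x)=e(\langle v_j(b),x\rangle)\prod_{i=1}^rG_j(x+z_i/\sqrt{n_j}).$$
We regard the first factor as a product of $\sum|b_k|$ plane waves. For large $j$ their frequencies contain no antipodal pair and lie outside the spectrum of $G_j$, which is symmetric.

The number $c_j(v)$ is a sum over $r$-tuples of frequencies of $G_j$. From each tuple remove a maximal family of disjoint antipodal pairs. There are $O_r(1)$ choices for their positions, and summing absolute values over each pair gives a factor at most $1$. By Lemma \ref{lem:corr}, applied to the remaining frequencies together with the plane waves, the tuples in which something remains contribute $o(1)$.

The completely paired tuples occur only if $v_j(b)=v$. Those with more than one pairing contribute $O_r(\sum_{|k|>K_j}|a_{j,k}|^4)=o(1)$. By Wick's formula we conclude that, for fixed $v$,
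$$c_j(v)\to\begin{cases}\E[G(z_1)\cdots G(z_r)]&\text{if }b\in\Mc\text{ and }v=v(b),\\0&\text{otherwise.}\end{cases}$$
By \eqref{eq:vdc} and Lemma \ref{lem:tail}, the frequencies $|v|\ge R$ contribute $O(R^{-\kappa/2})$ to $\E[\Pi_j(x_j)]$, uniformly in $j$. In view of \eqref{eq:char},
$$\E[\Pi_j(x_j)]\to\E[\zeta^b\,G(z_1)\cdots G(z_r)],$$
where, given $t$, the variable $\zeta$ is uniform on $\Gc_{\gamma(t)+y}$.

A law with bounded or Gaussian marginals is determined by its moments. Hence any finitely many of the variables $e(\langle\lambda_{j,k},x_j\rangle)$ and $G_j(x_j+z/\sqrt{n_j})$ converge jointly to the corresponding $\zeta_k$ and $G(z)$. Finally, by \eqref{eq:restr}, the terms of $F_j-G_j$ with $|k|>K$ contribute at most $O(\sum_{|k|>K}|\alpha_k|^2)+o(1)$ in mean square at each point $z$. Letting $K\to\infty$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:pair}}\label{sec:pair}

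\subsection{Auxiliary lemmas}

Let $\Uc_m$ be the set of projective points $u=(u_1:\dots:u_m)$ with $u_i\in\K^*$ and $\sum u_i=0$. The following consequence of Theorem \ref{th:V} is proved in Appendix \ref{app:V}.

\begin{lemma}\label{lem:cover}
For all $m\ge2$ and $\eps>0$ there is $\eta=\eta(m,\eps)>0$, and for each $A\ge1$ there is $C=C(m,\eps,A)$, with the following property. Let $H\ge C$, and let $\Pc$ be a set of primes with $w(\Pc)\le AH$. Then there is a set $\mathcal R\subset\K^*$ of at most $C$ elements such that, whenever $u\in\Uc_m$ satisfies
\begin{equation}\label{eq:cover}
h(u)\le AH,\qquad w(\Supp u\setminus\Pc)\le\eta H,
\end{equation}
for every $i$ there are $l\ne i$ and $r\in\mathcal R$ with $h(ru_i/u_l)\le\eps H$.
\end{lemma}

The next lemma allows us to replace one of two variables by a constant in any inequality between them.

\begin{lemma}\label{lem:freeze}
Assume \eqref{eq:pair}. For all $i\ne l$ and every real function $\varphi$ of two variables, there is $z\in\K^*$ with
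$$\Pb\big(\varphi(z,X_l)\le\varphi(X_i,X_l)\big)\ge\frac1{8B^2}.$$
\end{lemma}

\begin{proof}
Put $\tau=1/(4B^2)$ and $M(x,y)=\mu_i\{z:\varphi(z,y)\le\varphi(x,y)\}$. For fixed $y$ we have $\mu_i\{x:M(x,y)<\tau\}\le\tau$, as one sees by taking an atom $x$ in this set with $\varphi(x,y)$ maximal. By \eqref{eq:pair}, $M(X_i,X_l)\ge\tau$ with probability at least $1/2$. Hence $\E[M(X_i,X_l)]\ge\tau/2$, and this expectation is the $\mu_i$-integral over $z$ of the probability in question.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pair}}

\begin{proof}
To \emph{restrict} will mean to condition on an event whose probability $p$ is bounded below in terms of $m$ and $B$. This preserves the hypotheses, with $B/p$ in place of $B$, and we do it $O_m(1)$ times. A \emph{value} of $X=(X_1,\dots,X_m)$ is one taken with positive probability.

If $X_1/X_2$ is constant, then \eqref{eq:pair} shows that $\mu_1$ has an atom of mass at least $B^{-2}$. This settles $m=2$. By Northcott's theorem and a restriction, it also settles every case in which $h(X)$ is bounded in terms of $m$ and $B$. We proceed by induction on $m$.

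\smallskip
\emph{Step 1: a base point.} By Lemma \ref{lem:freeze} we may restrict so that
$$h(z/X_1)\le h(X_2/X_1)\le h(X)$$
for a constant $z$. Let $x^0$ be a value of $X$ of least height $h_0$, and put $Y_i=X_i/x_i^0$ and $d_i=h(Y_i)$. Then $d_1\le h(X)+h_0$, and so
\begin{equation}\label{eq:d}
d_i\le d_1+h(X)+h_0\le4h(X),\qquad h(X)\le h_0+m\max_id_i.
\end{equation}
We have $|Y_i|=1$ and
\begin{equation}\label{eq:Y}
Y_i=-\sum_{l\ne i}\frac{x_l^0}{x_i^0}\,Y_l.
\end{equation}
Since $|Y_i|=1$, only the finite places contribute to $h(Y_i)$. The ultrametric inequality therefore gives
\begin{equation}\label{eq:share}
d_i\le mh_0+\sum_{l\ne i}d_l.
\end{equation}

\smallskip
\emph{Step 2: a single scale.} We claim that, after restricting,
\begin{equation}\label{eq:scale}
H\le h(X)\ll_mH
\end{equation}
for a constant $H$. If $h(X)\le4m^2h_0$ with probability at least $1/2$, take $H=h_0$. Otherwise restrict to $h(X)>4m^2h_0$. By \eqref{eq:d} the largest $d_i$ is at least $h(X)/(2m)$, and then by \eqref{eq:share} another $d_l$ is at least $h(X)/(4m^2)$. Restrict so that $i$ and $l$ are fixed. Now $d_i$, $d_l$ and $h(X)$ are comparable within factors $O_m(1)$.

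Here $d_i$ is a function of $X_i$, and $d_l$ is a function of $X_l$. Apply Lemma \ref{lem:freeze} to the function $\varphi$ equal to $0$ when these are so comparable, and to $1$ otherwise. After restricting, $d_l$ is comparable to a constant, which proves \eqref{eq:scale}. We may assume that $H$ exceeds any given function of $m$ and $B$.

\smallskip
\emph{Step 3: a common set of primes.} Let $\eps=1/(4m^2)$, and take $\eta=\eta(m,\eps)$ from Lemma \ref{lem:cover}. By \eqref{eq:d} and \eqref{eq:scale} we may discard from $\mu_i$ all atoms $x$ except those with $h(x/x_i^0)\ll_mH$, without affecting \eqref{eq:pair}. Put
$$q_i(p)=\mu_i\{x:\ p\in\Supp(x/x_i^0)\}.$$
Then $\sum_pq_i(p)\log p\ll_mH$ by \eqref{eq:supp}. For a small $\tau>0$ define
$$\Pc=\Supp x^0\cup\{p:\ \max_iq_i(p)\ge\tau\},\qquad\text{so that}\quad w(\Pc)\ll_mH/\tau.$$

Let $p\in\Supp X\setminus\Pc$. Then $p\in\Supp Y_i$ for some $i$. As $Y_i\overline{Y_i}=1$, the number $Y_i$ has negative valuation at some prime above $p$. The coefficients in \eqref{eq:Y} are units there, so $p\in\Supp Y_l$ for some $l\ne i$ as well. Hence
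$$w(\Supp X\setminus\Pc)\le\sum_{i\ne l}w_{il},\qquad w_{il}=w\big((\Supp Y_i\cap\Supp Y_l)\setminus\Pc\big).$$
The integral of $w_{il}$ against $\mu_i\otimes\mu_l$ is $\sum_{p\notin\Pc}q_i(p)q_l(p)\log p\ll_m\tau H$. By Markov's inequality and \eqref{eq:pair},
$$\Pb(w_{il}>\eta H/m^2)\ll_mB\sqrt{\tau/\eta}.$$
Choose $\tau$ small in terms of $m$ and $B$. After restricting, $X$ satisfies \eqref{eq:cover} and $w(\Pc)\le AH$, with $A=A(m,B)$.

\smallskip
\emph{Step 4: a shorter relation.} Apply Lemma \ref{lem:cover}, and restrict so that the index $l$ and the element $r$ attached to each $i$ are fixed. Then use Lemma \ref{lem:freeze} once for each $i$, to replace $X_l$ by a constant. We obtain constants $z_i$ with $h(X_i/z_i)\le\eps H$ for all $i$.

We finish with the usual gap principle. Fix a value $x^1$ of $X$. The vectors $(X_i/x_i^1)_i$ have height at most $2m\eps H$ and lie in the hyperplane $\sum x_i^1\xi_i=0$. If they spanned it, then $x^1$ would be proportional to the vector of signed maximal minors of $m-1$ of them, whence
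$$H\le h(x^1)\le2m^2\eps H+\log m!=H/2+\log m!.$$
This is false for large $H$. So all values of $X$ satisfy a second relation $\sum e_iX_i=0$, with constants $e_i\in\K$ that are not all equal.

Choose $k$ with $e_k\ne e_1$. The variables $(e_i-e_k)X_i$ with $e_i\ne e_k$ sum to zero. They include the one with $i=1$, and there are at least $2$ and at most $m-1$ of them. They satisfy the hypotheses with correspondingly dilated measures, and the induction hypothesis gives the required atom.
\end{proof}

\section{Proofs of Propositions \ref{prop:nonzero} and \ref{prop:ui}}\label{sec:zeros}

\subsection{Proof of Proposition \ref{prop:nonzero}}

We adapt Zygmund's uniqueness argument for lacunary series \cite{Zy}, together with the use of small translations as in Nazarov \cite{Na}.

\begin{proof}
Translating $\Cc$, we may assume $y=0$. If $\nu_0\ne0$, then $G(0)$ has a density and there is nothing to prove. Let $\nu_0=0$, so that $\alpha_1\ne0$. Denote by $Q$ the law of $(t,\zeta)$, where $t$ is uniform on $[0,L]$ and $\zeta$ is uniform on $\Gc_{\gamma(t)}$. For $c\in\ell^2(\pm I)$ put $\phi_c=\sum c_k\zeta_k$. Passing to the limit in \eqref{eq:restr} by means of \eqref{eq:vdc} and \eqref{eq:char} gives
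\begin{equation}\label{eq:L4}
\|\phi_c\|_{L^4(Q)}\ll\|c\|_2.
\end{equation}
We must show that $E=\{\phi_\alpha=0\}$ is $Q$-null.

We claim that for every $\psi\in L^2(Q)$,
\begin{equation}\label{eq:toeplitz}
\int\psi\,|\phi_c|^2\,dQ\to\int\psi\,dQ\qquad(K\to\infty),
\end{equation}
uniformly over unit vectors $c$ supported on $|k|>K$. By \eqref{eq:L4} and density, we may take $\psi=1_J(t)\zeta^b$ and $c$ finitely supported. The diagonal terms of $|\phi_c|^2$ give $\int\psi\,dQ$. A pair $k\ne l$ contributes only if $v_j(b)+\lambda_{j,k}-\lambda_{j,l}$ is eventually equal to some $v$, and then it contributes $O(|c_kc_l|(1+|v|)^{-\kappa})$. Each $v$ arises from at most two pairs. Given $R$, only $|v|\ge R$ can therefore occur once $K$ is large, and Lemma \ref{lem:tail} bounds the total by $O_b(R^{-\kappa/2})$. This proves \eqref{eq:toeplitz}.

Suppose that $Q(E)>0$. By \eqref{eq:toeplitz} and \eqref{eq:L4} there are $K$ and $\eta>0$ such that $\int_{E'}|\phi_c|^2dQ>0$ for all unit $c$ supported on $|k|>K$ and all $E'\subset E$ with $Q(E\setminus E')\le\eta$. For such $E'$, the space of $c\in\ell^2(\pm I)$ with $\phi_c=0$ on $E'$ has dimension at most $2K$.

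The group $\Gc_0$ acts on $\zeta$ by multiplication and preserves $Q$. For $g\in\Gc_0$ put $g\alpha=(g_k\alpha_k)_k$. Then $\phi_{g\alpha}$ vanishes on $g^{-1}E$. By continuity of translation, $Q(E\setminus g^{-1}E)\le\eta/(2K+1)$ for all $g$ in a neighbourhood $U$ of the identity. Hence any $2K+1$ of the vectors $g\alpha$, $g\in U$, are linearly dependent.

As $\Gc_0$ is connected, a nonzero trigonometric polynomial on it factors through a finite-dimensional torus, and so vanishes only on a null set. In particular, distinct characters are linearly independent on $U$. Thus at most $2K$ distinct characters $g\mapsto g_k$ have $\alpha_k\ne0$. Only twins give the same character, so $\alpha$ is finitely supported.

Consequently $\phi_\alpha$ is a trigonometric polynomial on each coset $\Gc_{\gamma(t)}$. After twins are combined, the coefficient of $\zeta_1$ is either $\alpha_1$ or $\alpha_1+\alpha_le(\langle v,\gamma(t)\rangle)$ with $v\ne0$. Since $\Cc$ is curved, it vanishes for only finitely many $t$. Hence $Q(E)=0$, a contradiction.
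\end{proof}

\subsection{Proof of Proposition \ref{prop:ui}}

As in \cite{TZ} we count zeros by Jensen's formula, which we apply here on all scales at once.

\begin{proof}
Absorb $y_j$ into $F_j$ and drop the index $j$. Let $F_r^*(x)$ be the maximum of $|F(x+\xi)|$ over $\xi\in\mathbb C^2$ with $|\xi|\le r$. Taylor's formula gives $F_r^*\le\sum_\beta|\partial^\beta F|\,r^{|\beta|}/\beta!$. Applying \eqref{eq:restr} to each derivative, we get
\begin{equation}\label{eq:max}
\int_0^LF_r^*(\gamma(t))^2\,dt\ll e^{8\pi r\sqrt n}.
\end{equation}

Divide $[0,L)$ into half-open intervals of a fixed length $r_0$, so small that $\gamma$ extends holomorphically to the complex $3r_0$-neighbourhood of $[0,L]$ with $|\dot\gamma|\le2$. Call \emph{dyadic} these intervals and all those obtained from them by repeated bisection. The \emph{size} of $J$ is $\ell=\sqrt n\,|J|$. We say that a dyadic interval is \emph{crowded} if it contains more than $80\ell$ zeros of $g$.

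If $t$ lies in a crowded interval $J$, then Jensen's formula on the disc of radius $2|J|$ about $t$ gives
$$|g(t)|\le2^{-80\ell}F^*_{4|J|}(\gamma(t)).$$
Fix $R\ge1$, and let $U$ be the union of the crowded intervals of size at least $R$. Summing \eqref{eq:max} over the possible sizes yields
$$\int_U|g|^2\,dt\ll\sum_{\ell\ge R}4^{-80\ell}e^{32\pi\ell}\ll e^{-R}.$$
Thus $\meas U\le\meas\{|g|\le\eps\}+O(\eps^{-2}e^{-R})$ for every $\eps>0$. By \eqref{eq:tight},
\begin{equation}\label{eq:U}
\lim_{R\to\infty}\limsup_{j\to\infty}\meas U=0.
\end{equation}

For $R$ large, and then $j$ large, none of the initial intervals is crowded. Each maximal crowded interval in $U$ then has a parent which is not crowded, so $U$ contains at most $160\sqrt n\,\meas U$ zeros. Every other zero lies in an uncrowded dyadic interval with size in $[R,2R)$, and a window of length $n^{-1/2}$ meets at most two of these. Therefore
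$$\int_\R(N_j(t)-320R)_+\,dt\le160\meas U,$$
and \eqref{eq:U} completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:cover}}\label{app:V}

We apply Theorem \ref{th:V} to many solutions at once, so that their common primes are paid for only once. Obtaining uniformity from powers of a variety goes back to Caporaso, Harris and Mazur \cite{CHM}. The use of root covers and logarithmic differentials for this purpose is taken from Zhang and Zhang \cite{ZZ}, whose Theorem B is a related covering statement.

For a smooth point $x$ of a variety $V\subset\mathbb G_{\mathrm m}^M$, let
$$T_x=\{(\xi_i/x_i)_i:\ \xi\text{ is tangent to }V\text{ at }x\}.$$
The height of a linear subspace is that of its Pl\"ucker vector.

\begin{lemma}\label{lem:gauss}
Let $V\subset\mathbb G_{\mathrm m}^M$ be geometrically irreducible and defined over $\K$, and let $\eps>0$. There is a dense open set $V^\circ$ of smooth points such that, for all $\K$-rational $x\in V^\circ$,
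$$h(T_x)\le w\Big(\bigcup_i\Supp x_i\Big)+\eps\sum_ih(x_i)+O_{V,\eps}(1).$$
\end{lemma}

\begin{proof}
We may assume $r=\dim V\ge1$. Fix an integer $q\ge3/\eps$, and an irreducible component $V'$ of the preimage of $V$ under $y\mapsto(y_i^q)_i$. It maps finitely onto $V$. Let $X$ be a resolution of its closure in $(\Pb^1)^M$, defined over a number field $E$ containing $\K$ and the $q$-th roots of unity. For $x$ in a dense open subset of $V$, a preimage $y\in V'$ is a point of $X$, and $T_y=T_x$.

The $r$-fold wedge products of the forms $dy_i/y_i$ define global sections of $K_X\otimes\bigotimes_iy_i^*\mathcal O(2)$. Their values at $y$ form the Pl\"ucker vector of $T_y$. Hence
$$h(T_x)\le h_{K_X}(y)+2\sum_ih(y_i)+O(1).$$
The field $E(y)$ has bounded degree. Apart from a fixed finite set, only primes of $\bigcup\Supp x_i$ ramify in it. The Dedekind--Hensel bound for the different therefore gives $d(E(y))\le w(\bigcup\Supp x_i)+O(1)$.

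On a dense open set, an ample height on $X$ is $O(1+\sum h(y_i))$. Theorem \ref{th:V} now yields, outside a proper closed set,
$$h(T_x)\le w\Big(\bigcup_i\Supp x_i\Big)+3\sum_ih(y_i)+O(1).$$
It remains to note that $h(y_i)=h(x_i)/q$.
\end{proof}

For $u\in\Uc_m$ with $m\ge3$, let $\beta(u)$ be the least height of a vector $e\in\K^m$ whose entries are not all equal and which satisfies $\sum e_iu_i=0$.

\begin{lemma}\label{lem:many}
For all $m\ge3$, $D\ge1$ and $\eps>0$ there is $C$ such that every subset of $\Uc_m$ with more than $C$ elements contains $u^1,\dots,u^D$ with
$$\sum_{k=1}^D\beta(u^k)\le w\Big(\bigcup_k\Supp u^k\Big)+\eps\sum_{k=1}^Dh(u^k)+C.$$
\end{lemma}

\begin{proof}
Embed $\Uc_m$ in $\mathbb G_{\mathrm m}^{m-1}$ by the coordinates $u_i/u_m$. By Noetherian induction, $\Uc_m^D$ is covered by finitely many sets $V^\circ$ as in Lemma \ref{lem:gauss}, applied with $\eps/m$. Here each $V$ is irreducible and is the Zariski closure of a subset of $\Uc_m^D$, hence is defined over $\K$.

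Let $V_k$ be the closure of the projection of $V$ to the first $k$ factors, with $V_0$ a point. In the course of the induction we may shrink $V^\circ$ so that two more properties hold. First, each projection $V^\circ\to V_k$ has rank $\dim V_k$ everywhere. Second, if $\dim V_k=\dim V_{k-1}$, then the fibres of $V_k\to V_{k-1}$ over the image of $V^\circ$ are finite and of bounded size.

Choose $u^1,\dots,u^D$ successively in the given set, so that $u^k$ avoids all these finite fibres over $(u^1,\dots,u^{k-1})$. This is possible if $C$ is large. The tuple $x=(u^1,\dots,u^D)$ then lies in some $V^\circ$ with $\dim V_k>\dim V_{k-1}$ for every $k$.

Consider the vectors of $T_x$ that vanish in the first $k-1$ factors, and let $E_k$ be their projection to the $k$-th factor. Then $E_k\ne0$. A block triangular basis of $T_x$ shows that all products of Pl\"ucker coordinates of $E_1,\dots,E_D$ occur among those of $T_x$. Hence $\sum_kh(E_k)\le h(T_x)$.

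By Cramer's rule $E_k$ contains a nonzero $\K$-rational vector $e$ with $h(e)\le h(E_k)$. Differentiating the equation $\sum_{i<m}u_i/u_m=-1$ gives $\sum_{i<m}e_iu_i^k=0$. The vector $(e,0)$ shows that $\beta(u^k)\le h(E_k)$, and Lemma \ref{lem:gauss} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
For $m=2$ take $\mathcal R=\{1\}$. For $m\ge3$ we argue by induction. Choose $\eta\le\min(1,\eps)/8$ with $17m\eta\le\eta(m',\eps/2)$ for all $2\le m'<m$.

Consider first the points $u$ satisfying \eqref{eq:cover} with $\beta(u)>3\eta H$. If their number exceeded the constant of Lemma \ref{lem:many}, applied with $D=\lceil A/\eta\rceil$ and with $\eta/(2A)$ in place of $\eps$, we would have
$$3D\eta H\le AH+D\eta H+\tfrac12D\eta H+O(1).$$
This fails for large $H$. So there are boundedly many such $u$, and we put all their ratios $u_l/u_i$ into $\mathcal R$.

For any other $u$, take a relation $\sum e_lu_l=0$ with $h(e)\le3\eta H$ and the $e_l$ not all equal. Given $i$, choose $k$ with $e_k\ne e_i$. The nonzero numbers $e_l'=e_l-e_k$ form a vector of height at most $4\eta H$, for large $H$. The numbers $u_l'=e_l'u_l$ define a point of $\Uc_{m'}$ with $2\le m'<m$, and the index $i$ is among those retained. By \eqref{eq:supp},
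$$h(u')\le2AH,\qquad w(\Supp u'\setminus\Pc)\le17m\eta H.$$
Add to $\mathcal R$ the sets given by the induction hypothesis for $(m',\eps/2,2A)$, $2\le m'<m$. We obtain $l\ne i$ and $r\in\mathcal R$ with $h(ru_i'/u_l')\le\eps H/2$. Then $h(ru_i/u_l)\le\eps H/2+4\eta H\le\eps H$.
\end{proof}

\section{A lower bound for the nodal length}\label{app:len}

If all nodal domains are convex, Lemma \ref{lem:len} follows from an inequality of P\'olya \cite{Po}. A bound with a smaller constant holds on all closed surfaces at high energy, by Savo \cite{Sv}.

\begin{proof}[Proof of Lemma \ref{lem:len}]
Dilate the torus by $2\pi\sqrt n$, so that $\Delta F+F=0$, and let $Z=F^{-1}(0)$. We must show that $\pi\len(Z)$ is at least the area of the torus. Near each of the finitely many singular points of $Z$, the function $F$ is a homogeneous harmonic polynomial of some degree $k\ge2$, plus terms of higher order.

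Outside $Z$ put
$$p=\frac{\nabla F}{F},\qquad r=|p|,\qquad Y=\frac{\arctan r}{r}\,p.$$
The matrix $Dp$ is symmetric, with trace $-1-r^2$. Let $b$ be its diagonal entry in the direction orthogonal to $p$. Then
$$\dv Y=-1+b\,\omega(r),\qquad\text{where}\quad\omega(r)=\frac{\arctan r}{r}-\frac1{1+r^2}\ge0,$$
and $\det Dp\le b(-1-r^2-b)\le-(1+r^2)b$. Consequently
\begin{equation}\label{eq:div}
-\dv Y\ge1+\frac{\omega(r)}{1+r^2}\det Dp.
\end{equation}

The field $Y$ is bounded and smooth off $Z$. Its divergence is integrable, since $|b\,\omega(r)|\ll|\nabla^2F|/|\nabla F|$. At regular boundary points of a nodal domain, $Y$ is $\pi/2$ times the inner normal. So the left side of \eqref{eq:div} has integral $\pi\len(Z)$.

Since $r\to\infty$ at $Z$, the sets $\{r\le R\}$ are compact and exhaust the complement of $Z$. It suffices to show that the last term of \eqref{eq:div} has nonnegative integral over each of them. By the area formula this follows if, for every regular value $q$ of $p$,
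$$\sum_{p(x)=q}\operatorname{sgn}\det Dp(x)\ge0.$$
This is the sum of the indices of the vector field $\nabla F-Fq$ at its zeros outside $Z$. Its remaining zeros are the singular points of $Z$, where the index is $1-k<0$. The total index on a torus is zero, and the claim follows.
\end{proof}

\end{document}
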